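\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand\NN{\mathbb{N}}
\newcommand\RR{\mathbb{R}}
\newcommand\dist{\operatorname{dist}}
\newcommand\supp{\operatorname{supp}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title[Abelian Polish groups and essential countability]{Abelian Polish groups and essentially countable orbit equivalence relations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct an abelian Polish group that is not locally compact, although each of its Borel actions induces an essentially countable orbit equivalence relation. This answers a question of Kechris from 1992 in the negative. The group is a separable $p$-Banach space, with $0<p<1$ arbitrary. All of its proper closed subspaces are finite-dimensional, so it also solves the atomic space problem. In addition, we characterize the abelian Polish groups that do have an action which is not essentially countable.
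\end{abstract}

\maketitle

\section{Introduction}

This paper is about abelian Polish groups that are not locally compact, and about the sets that witness this. Call a subset $A$ of such a group \emph{wide} if there is no neighborhood $V$ of $0$ for which $A\cap V$ is totally bounded. Let $\Sigma(A)$ be the set of all sums $\pm a_1\pm\dots\pm a_n$ of distinct elements of $A$. In familiar groups, such as $\mathbb{Z}^\NN$ or a Banach space, a wide set can be chosen so that $\Sigma(A)$ is far from dense. Our structure theorem (Theorem~\ref{thMain}) says that this is not always possible: \emph{for every $0<p<1$ there is a separable infinite-dimensional $p$-Banach space in which $\Sigma(A)$ is dense for every wide set $A$.}

In particular, all proper closed subspaces of this space are finite-dimensional. Spaces with this property are called \emph{atomic}, and the question of their existence goes back to Pe\l czy\'nski around 1960; see \cite{Re}. The closest earlier example is due to Kalton \cite{Ka}. It is a quasi-Banach space whose closed infinite-dimensional subspaces all contain one fixed line. (The nonexistence of atomic quasi-Banach spaces is announced in \cite{Ev}. We have seen only the abstract of that work, and its claim is incompatible with Corollary~\ref{coAtomic}.)

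Our motivation comes from orbit equivalence relations. An equivalence relation is \emph{essentially countable} if it is Borel reducible to a Borel equivalence relation with countable classes. Kechris \cite{Ke92} proved that every Borel action of a locally compact Polish group induces an essentially countable relation, and asked whether this property characterizes local compactness among Polish groups. A positive answer is known for many classes of groups:
\begin{itemize}
\item groups with a free Borel action preserving a probability measure (Feldman and Ramsay \cite{FR});
\item separable Banach spaces (Solecki \cite{So});
\item groups with no complete left-invariant metric (Thompson \cite{Th});
\item abelian pro-countable groups and, more generally, abelian isometry groups of locally compact separable metric spaces (Malicki \cite{Ma});
\item all isometry groups of locally compact separable metric spaces (Kechris, Malicki, Panagiotopoulos and Zielinski \cite{KMPZ}).
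\end{itemize}
Further examples are in \cite{AR}. The problem had remained open even for abelian groups; see \cite{KMPZ}.

We find the exact form that Malicki's theorem takes for arbitrary abelian Polish groups (Theorem~\ref{thChar}). Such a group has an action that is not essentially countable if and only if one of its quotients contains a wide set $\{h_1,h_2,\dots\}$ with $\bigcap_n\overline{\Sigma(\{h_j:j>n\})}=\{0\}$. Together with the structure theorem, this shows that \emph{the answer to Kechris's question is negative} (Theorem~\ref{thKechris}). By Solecki's result, the range $p<1$ in our example cannot be extended to $p=1$.

The construction builds on ideas from Banach space theory. We use Schlumprecht's norm \cite{Sch}, rapidly increasing sequences \cite{Sch,GM}, auxiliary norms similar to those of \cite{AS}, the entropy method of Odell and Schlumprecht \cite{OS}, and Maurey--Rosenthal coding \cite{MR}. The idea of producing a singular twisted sum of $\ell_1$ by such means is Kalton's \cite{Ka}. There are two new points. First, a group action gives access only to sums with coefficients $\pm1$, so the distortion argument must be carried out without rescaling vectors. Second, we twist by infinitely many functionals at once and then divide by a compact perturbation of the fiber, which makes the image of the fiber dense.

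\section{Notation and basic facts}

We put $\NN=\{1,2,\dots\}$. Abelian Polish groups are written additively and carry a compatible invariant metric $d$, which is automatically complete. The open ball of radius $r$ about $0$ is $B(r)$. Quotients by closed subgroups carry the quotient metric. We count the empty sum $0$ as an element of $\Sigma(A)$. Removing finitely many points from a wide set leaves a wide set. We put
\[ \Sigma_\infty(A)=\bigcap\{\overline{\Sigma(A\setminus B)}: B\subseteq A\text{ finite}\}. \]

For an action of $G$ on $X$, the stabilizer of $x$ is denoted by $G_x$. The action is called essentially countable if its orbit equivalence relation is. Every Borel action of a Polish group on a standard Borel space is Borel isomorphic to a continuous action on a Polish space \cite[Theorem 5.2.1]{BK}. The standard Borel space of closed subsets of a Polish space $X$ is denoted by $\mathcal F(X)$. We use the basic facts on Baire category from \cite{Ke95}, in particular the following two. Category quantifiers preserve Borel sets \cite[16.1]{Ke95}. A separable metrizable space that is a continuous open image of a Polish space is Polish \cite[8.19]{Ke95}.

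The next lemma is due to Kechris (see \cite{Hj}). We recall its short proof.

\begin{lemma}\label{leKe}
Let $E$ be a Borel equivalence relation on a standard Borel space $X$, and let $\varphi$ be a Borel map from $X$ to a standard Borel space. Suppose that $\varphi(x)=\varphi(y)$ implies $xEy$, and that $\varphi$ takes countably many values on each $E$-class. Then $E$ is essentially countable.
\end{lemma}

\begin{proof}
Put $P=\varphi[X]$ and $R=(\varphi\times\varphi)[E]$. Then $R$ is an equivalence relation on $P$ with countable classes, and both $R$ and $P^2\setminus R=(\varphi\times\varphi)[X^2\setminus E]$ are analytic. An analytic set with countable sections is contained in a Borel set with countable sections \cite[35.13]{Ke95}. By separation, there is therefore a Borel set $R'$ with countable sections such that $R'\cap P^2=R$. The first reflection theorem \cite[35.10]{Ke95} gives a Borel set $P'\supseteq P$ on which $R'$ is an equivalence relation. Now $\varphi$ reduces $E$ to the restriction of $R'$ to $P'$.
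\end{proof}

Vector spaces are real. For $0<p<1$, a \emph{$p$-norm} satisfies the axioms of a norm with the triangle inequality replaced by $\|x+y\|^p\le\|x\|^p+\|y\|^p$. A \emph{$p$-Banach space} is a $p$-normed space that is complete in the metric $d(x,y)=\|x-y\|^p$. We need the following theorem; see \cite[Chapter 1]{KPR}.

\begin{theorem}[Aoki, Rolewicz]\label{thAR}
For every $0<p<1$ there is a constant $C$ with the following property. If $q$ is a quasi-norm with $q(x+y)\le 2^{1/p-1}(q(x)+q(y))$, then there is a $p$-norm such that $\|x\|\le q(x)\le C\|x\|$.
\end{theorem}

Let $c_{00}$ be the space of finitely supported real sequences, with unit vectors $e_i$ and pairing $\ip xy=\sum_i x(i)y(i)$. The operations $xy$, $|x|$, $x^{\pm}$, $\sqrt x$, $x\wedge y$ and the order $\le$ are coordinatewise. For $E\subseteq\NN$, we write $Ex$ for the restriction of $x$ to $E$. We write $x\prec y$ if $\max\supp x<\min\supp y$. A \emph{block sequence} is a sequence $x_1\prec x_2\prec\cdots$ of nonzero vectors. A \emph{probability vector} is a $u\in c_{00}$ with $u\ge0$ and $\|u\|_1=1$.

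For $t\ge1$ put
\[ f(t)=4+\ln t,\qquad \rho(t)=t/f(t). \]
The function $\rho$ is increasing and concave, and $\rho\ge1/4$. Also, $f(s)f(t)\ge4f(st)$ and $f(t)\le4\sqrt t$.

Let $\|\cdot\|_S$ be Schlumprecht's norm for the function $f$. It satisfies
\[ \|x\|_S=\max\Big\{\|x\|_\infty,\ \sup_{n\ge2}\frac{\nu_n(x)}{f(n)}\Big\},\qquad\text{where }\ \nu_n(x)=\sup\sum_{i=1}^n\|E_ix\|_S, \]
the last supremum being over pairwise disjoint, possibly empty, intervals $E_1,\dots,E_n$. It is the increasing limit of the norms obtained by iterating this formula, starting from $\|\cdot\|_\infty$. The norms $\|\cdot\|_S=\nu_1\le\nu_2\le\cdots$ are monotone in $|x|$, and
\[ \|x\|_S\le\|x\|_1,\qquad \nu_n(x)\le f(n)\|x\|_S. \]

\section{Main results}

We start with a version of the usual estimate for rapidly increasing sequences. Its hypothesis allows $\nu_k(x_r)$ to grow with $k$, and this will let us avoid rescaling.

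\begin{lemma}\label{leRIS}
Let $x_1\prec\dots\prec x_N$, and let $N\le K_1\le\dots\le K_N$ be integers with $f(K_r)\ge\max\supp x_{r-1}$ for $r\ge2$. Suppose that
\[ \nu_k(x_r)\le f(Nk)/f(N)\quad\text{for all } r\le N \text{ and } k\le K_r. \]
Then $\nu_n(x_1+\dots+x_N)\le50N/f(N)$ for every $n\le\sqrt N$.
\end{lemma}

\begin{proof}
Note that $\|x_r\|_\infty\le\|x_r\|_S\le1$. For an interval $I\subseteq\{1,\dots,N\}$ put $x_I=\sum_{r\in I}x_r$. Let $c$ be the maximum of $\|x_I\|_S/\rho(|I|)$ over nonempty intervals $I$.

Suppose first that $|I|\le m$ and that $K_r\ge n$ for all $r\in I$. Let $E_1,\dots,E_n$ be disjoint intervals, and put $I_i=\{r\in I:\supp x_r\subseteq E_i\}$. If $l$ of the intervals $I_i$ are nonempty, where $1\le l\le\min(m,n)$, then concavity gives
\[ \sum_i\|x_{I_i}\|_S\le c\,l\rho(m/l)=\frac{cm}{f(m/l)}. \]
At most $\min(m,2n)$ of the supports of the $x_r$, $r\in I$, meet some $E_i$ without being contained in it. Each such $x_r$ contributes at most $\nu_n(x_r)\le1+f(n)/f(N)$ to $\sum_i\|E_ix_I\|_S$. Hence
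\begin{equation}\label{eqRIS}
\nu_n(x_I)\le\frac{cm}{f(m/\min(m,n))}+\min(m,2n)\Big(1+\frac{f(n)}{f(N)}\Big).
\end{equation}
For $m\le N$ we have
\[ f(n)f\Big(\frac m{\min(m,n)}\Big)\ge4f(m),\qquad\frac{\min(m,2n)}{f(n)}\le2\rho(m),\qquad\frac m{f(N)}\le\rho(m). \]
So \eqref{eqRIS} yields $\nu_n(x_I)/f(n)\le(c/4+3)\rho(m)$.

Now let $I$ be any interval of size $m\ge1$, and let $n\ge2$. Split $I$ into the initial part $I'=\{r\in I:K_r<n\}$ and the rest, to which the above applies. If $I'$ is nonempty and $r_0=\max I'$, then $\|\sum_{r<r_0}x_r\|_1\le f(K_{r_0})\le f(n)$. Therefore
\[ \nu_n(x_{I'})/f(n)\le1+\|x_{r_0}\|_S\le2\le8\rho(m). \]
It follows that $\|x_I\|_S\le(c/4+11)\rho(m)$. Thus $c\le c/4+11$, and $c\le15$.

Finally, for $n\le\sqrt N$, apply \eqref{eqRIS} to $I=\{1,\dots,N\}$. Since $f(N/n)\ge f(N)/2$, we get $\nu_n(x_I)\le30\rho(N)+4\sqrt N\le46\rho(N)$.
\end{proof}

Let $P_n$ be the set of probability vectors $u$ for which there are $x,x^*\ge0$, supported in $\supp u$, such that
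\[ \|u-xx^*\|_1\le\tfrac1{50},\qquad\nu_n(x)\le100,\qquad\ip{x^*}z\le\|z\|_S\ \text{ for all }z\in c_{00}. \]
Clearly $P_{n+1}\subseteq P_n$. It is important that the next lemma holds for \emph{every} $N\ge n^2$.

\begin{lemma}\label{leAv}
If $N\ge n^2$, then every infinite block sequence $(u_r)$ of probability vectors has $N$ distinct terms whose average belongs to $P_n$.
\end{lemma}

\begin{proof}
Put $\epsilon=10^{-4}$. For $K\in\NN$ define the norm
\[ q_K(z)=\max_{k\le K}\frac{f(N)}{f(Nk)}\,\nu_k(z). \]
Then $\|z\|_S=q_1(z)\le q_2(z)\le\dots\le f(N)\|z\|_S$. For a probability vector $u$, let $\Phi_K(u)$ be the maximum of $\sum_{i\in\supp u}u(i)\ln x(i)$ over all $x\ge0$ with $\supp x=\supp u$ and $q_K(x)\le1$. It is attained, by compactness.

The numbers $\Phi_1(u)-\Phi_K(u)$ are nondecreasing in $K$ and lie in $[0,\ln f(N)]$. Pass to a subsequence along which $\Phi_1(u_r)-\Phi_K(u_r)$ converges for every $K$. The limits form a bounded monotone sequence, so there is $K_0$ such that, for every $K$,
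\begin{equation}\label{eqStab}
\Phi_K(u_r)>\Phi_{K_0}(u_r)-\epsilon\quad\text{for all sufficiently large }r.
\end{equation}

Let $y_r$ be a maximizer for $\Phi_{K_0}(u_r)$. Put $x_r^*=u_r/y_r$ on $\supp u_r$, and $x_r^*=0$ elsewhere. Suppose that $z\ge0$ is supported in $\supp u_r$ and $q_{K_0}(z)\le1$. Differentiating the maximized function along the segment from $y_r$ to $z$ gives $\ip{x_r^*}z\le1$. By monotonicity, $\ip{x_r^*}z\le q_{K_0}(z)$ for all $z$.

On a finite-dimensional space, the dual ball of a maximum of finitely many norms is the convex hull of their dual balls. So, if $E_r$ is the smallest interval containing $\supp u_r$, there are $\lambda_{r,k}\ge0$ with $\sum_{k\le K_0}\lambda_{r,k}=1$ and
\[ \ip{x_r^*}z\le\sum_{k\le K_0}\lambda_{r,k}\frac{f(N)}{f(Nk)}\,\nu_k(E_rz)\quad\text{for all }z. \]
After passing to a further subsequence, there are numbers $\mu_k$ with $\sum_{k\le K_0}\mu_k\le2$ and $\lambda_{r,k}\le\mu_k$ for all $r,k$. For any $r_1<\dots<r_N$ we have $\sum_i\nu_k(E_{r_i}z)\le\nu_{Nk}(z)\le f(Nk)\|z\|_S$. Hence
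\begin{equation}\label{eqDual}
\sum_{i\le N}\ip{x_{r_i}^*}z\le2f(N)\|z\|_S.
\end{equation}

Choose $K_1,r_1,K_2,r_2,\dots,K_N,r_N$ in this order, both sequences increasing, so that $K_1\ge\max(N,K_0)$, $f(K_i)\ge\max\supp u_{r_{i-1}}$ for $i\ge2$, and \eqref{eqStab} holds for $K=K_i$, $r=r_i$. Let $x_i$ be a maximizer for $\Phi_{K_i}(u_{r_i})$, and put
\[ x=\frac{2f(N)}N\sum_{i\le N}x_i,\qquad x^*=\frac1{2f(N)}\sum_{i\le N}x^*_{r_i}. \]
Lemma~\ref{leRIS} gives $\nu_n(x)\le100$, and \eqref{eqDual} gives $\ip{x^*}z\le\|z\|_S$.

The vector $xx^*$ is the average of the vectors $x_ix_{r_i}^*$. So it remains to check that $\|u-w\|_1\le1/50$ for $u=u_{r_i}$ and $w=x_ix_{r_i}^*$. We have $\|w\|_1\le q_{K_0}(x_i)\le1$. By \eqref{eqStab} and the inequality $\ln t\le2(\sqrt t-1)$,
\[ -\epsilon<\sum_{j\in\supp u}u(j)\ln\frac{w(j)}{u(j)}\le2\ip{\sqrt u}{\sqrt w}-2. \]
Thus $\|\sqrt u-\sqrt w\|_2^2\le\epsilon$, and
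\[ \|u-w\|_1\le\|\sqrt u-\sqrt w\|_2\,\|\sqrt u+\sqrt w\|_2\le2\sqrt\epsilon=\tfrac1{50}.\qedhere \]
\end{proof}

Fix even integers $N_t$, $t\in\NN$, with $N_{t+1}\ge N_t^2$ and $f(N_t)\ge(5000t)^2$. Let $C_t$ be the set of $w\in c_{00}$ such that $\|w\|_1\le1$ and $0\le w\le xx^*$ for some nonnegative $x,x^*\in c_{00}$ satisfying
\[ \nu_n(x)\le5000\ \text{ for }n\le\sqrt{N_t},\qquad\ip{x^*}z\le\frac{\nu_{N_t}(z)}{f(N_t)}\ \text{ for all }z. \]
If $0\le w'\le w\in C_t$, then $w'\in C_t$. We say that $y\in c_{00}$ has \emph{type} $t$ if $\|y\|_1=1$ and there is $w\in C_t$ with $w\le|y|$ and $\|w\|_1\ge49/50$.

\begin{lemma}\label{leType}
\begin{enumerate}
\item Let $(u_r)$ be a block sequence with $u_r\in P_r$ for all $r$. For every $t$, it has $N_t$ distinct terms whose average has type $t$.
\item If $w\in C_t$, $w'\in C_{t'}$ and $t<t'$, then $\ip{\sqrt w}{\sqrt{w'}}\le1/t$.
\end{enumerate}
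\end{lemma}

\begin{proof}
(1) Put $N=N_t$, and let $x_r,x_r^*$ witness that $u_r\in P_r$. Choose $N\le r_1<\dots<r_N$ with $f(r_i)\ge\max\supp u_{r_{i-1}}$ for $i\ge2$. Put
\[ u=\frac1N\sum_iu_{r_i},\qquad x=\frac{f(N)}N\sum_ix_{r_i},\qquad x^*=\frac1{f(N)}\sum_ix^*_{r_i}. \]
Lemma~\ref{leRIS}, applied to the vectors $x_{r_i}/100$ with $K_i=r_i$, gives $\nu_n(x)\le5000$ for $n\le\sqrt N$. The $x^*_{r_i}$ are supported in disjoint intervals, so $\ip{x^*}z\le\nu_N(z)/f(N)$. Since $\|u-xx^*\|_1\le1/50$, the vector $w=u\wedge xx^*$ shows that $u$ has type $t$.

(2) Let $w\le xx^*$ and $w'\le yy^*$ be as in the definitions of $C_t$ and $C_{t'}$. As $N_t\le\sqrt{N_{t'}}$, we have $\ip{x^*}y\le5000/f(N_t)$. Also, $\ip{y^*}x\le\|x\|_S\le5000$. By the Cauchy--Schwarz inequality,
\[ \ip{\sqrt w}{\sqrt{w'}}\le\ip{x^*}y^{1/2}\ip{y^*}x^{1/2}\le5000/\sqrt{f(N_t)}\le1/t.\qedhere \]
\end{proof}

Call $\mathcal H\subseteq c_{00}$ \emph{rich} if $\mathcal H=-\mathcal H$ and, for all $t,m\in\NN$, it contains a vector $y$ of type $t$ with $\min\supp y>m$. We now construct almost additive functions that are far from additive along every rich set.

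\begin{lemma}\label{leF}
Let $M\in\NN$ and $L=4^{4M+4}$. There is $F:c_{00}\to\RR$ such that:
\begin{enumerate}
\item $F(\lambda y)=\lambda F(y)$ for $\lambda\in\RR$, and $|F(y)|\le M\|y\|_1$;
\item $|F(y+z)-F(y)-F(z)|\le\|y\|_1+\|z\|_1$;
\item every rich set contains vectors $y_1\prec\dots\prec y_L$ with $\|y_i\|_1=1$ and
\[ F(y_1+\dots+y_L)-\sum_{i\le L}F(y_i)\ge ML/8. \]
\end{enumerate}
\end{lemma}

\begin{proof}
Put $K=4M$. Fix an injection $\sigma$ from the set of finite sequences of finite subsets of $\NN$, including the empty sequence, into $\{t\in\NN:t\ge L^2\}$. Call a vector \emph{special} if it has the form $w_1+\dots+w_L$, where
\[ w_1\prec\dots\prec w_L,\qquad\|w_i\|_1\ge\tfrac14,\qquad w_i\in C_{t_i},\qquad t_i=\sigma(\supp w_1,\dots,\supp w_{i-1}). \]
Let $S_k$ consist of $0$ and all nonnegative linear combinations of at most $2^k$ special vectors. For nonnegative $u\in c_{00}$ put
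\[ m_k(u)=\sup_{s\in S_k}\big(\|u\wedge s\|_1-2^{-k}\|s\|_1\big),\qquad\Lambda(u)=\sum_{k=1}^Km_k(u). \]
Each $m_k$ is positively homogeneous and $1$-Lipschitz for $\|\cdot\|_1$, and $0\le m_k(u)\le\|u\|_1$. Define
\[ F(y)=\tfrac14\big(\Lambda(y^+)-\Lambda(y^-)\big). \]
Then (1) is clear.

For nonnegative vectors we have $u\wedge s+v\wedge s'\le(u+v)\wedge(s+s')$ and $(u+v)\wedge s\le u\wedge s+v\wedge s$. These inequalities give, respectively,
\[ m_k(u)+m_k(v)\le m_{k+1}(u+v),\qquad m_k(u+v)\le m_{k+1}(u)+m_{k+1}(v). \]
Summing over $k\le K$, we obtain $|\Lambda(u+v)-\Lambda(u)-\Lambda(v)|\le\|u+v\|_1$. Given $y,z$, apply this twice to each of the two decompositions
\[ (y+z)^++y^-+z^-=(y+z)^-+y^++z^+. \]
This vector is nonnegative and at most $|y|+|z|$, so (2) follows.

For (3) we use the following observation:
\begin{equation}\label{eqSmall}
\text{if }\ip{\sqrt v}{\sqrt s}\le2\text{ for all special }s,\text{ then }m_k(v)\le\tfrac1{64}\text{ for }k\le K.
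\end{equation}
Indeed, for special $s$ and $\lambda\ge0$,
\[ \|v\wedge\lambda s\|_1-2^{-k}\|\lambda s\|_1\le2\sqrt\lambda-2^{-k-2}L\lambda\le2^{k+2}/L. \]
Adding at most $2^k$ such estimates gives $m_k(v)\le4^{k+1}/L\le1/64$.

Let $\mathcal H$ be rich. We choose $y_1\prec\dots\prec y_L$ in $\mathcal H$ and vectors $w_i,v_i$ recursively. At step $i$ put $t_i=\sigma(\supp w_1,\dots,\supp w_{i-1})$, and take $y_i$ of type $t_i$. Changing its sign if necessary, assume that $\|y_i^+\|_1\ge1/2$. Splitting the vector that witnesses the type, we get $w_i,v_i\in C_{t_i}$ with
\[ w_i\le y_i^+,\qquad v_i\le y_i^-,\qquad\|y_i^+-w_i\|_1\le\tfrac1{50},\qquad\|y_i^--v_i\|_1\le\tfrac1{50}. \]
Put $y=\sum_iy_i$, $w=\sum_iw_i$, $v=\sum_iv_i$. The vector $w$ is special and $w\le y^+$, so
\[ m_k(y^+)\ge(1-2^{-k})\|w\|_1\ge0.24L. \]

Let $s=w_1'+\dots+w_L'$ be any special vector, with associated indices $t_1',\dots,t_L'$. These indices are distinct and at least $L^2$. By Lemma~\ref{leType}(2), $\ip{\sqrt{w_i}}{\sqrt s}\le1+L/L^2\le2$ for each $i$.

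Next, consider $\ip{\sqrt v}{\sqrt s}=\sum_{i,j}\ip{\sqrt{v_i}}{\sqrt{w_j'}}$. The terms with $t_i\ne t_j'$ add up to at most $1$. If $t_i=t_j'$, then $i=j$ and $\supp w_l=\supp w_l'$ for all $l<i$. Let $i_0$ be the largest $i$ with $t_i=t_i'$. For $i<i_0$ the support of $w_i'$ equals that of $w_i$, so it is disjoint from $\supp v_i$. Thus, among the terms with $t_i=t_j'$, only the one with $i=j=i_0$ can be nonzero, and it is at most $1$. Hence $\ip{\sqrt v}{\sqrt s}\le2$.

By \eqref{eqSmall}, for $k\le K$ we have $m_k(y_i^+)\le\frac1{50}+\frac1{64}$ and $m_k(y^-)\le\frac L{50}+\frac1{64}$. Therefore
\[ m_k(y^+)-m_k(y^-)-\sum_i\big(m_k(y_i^+)-m_k(y_i^-)\big)\ge0.24L-2L\big(\tfrac1{50}+\tfrac1{64}\big)\ge L/8. \]
Summing over $k\le4M$ and dividing by $4$ gives (3).
\end{proof}

We are ready to define the space. Fix $0<p<1$, and let $C$ be the constant from Theorem~\ref{thAR}. Put $\kappa=2^{1/p-1}-1$ and $\theta=\min\{1,\frac12(\kappa/C)^p\}$. Starting with $M_0=L_0=1$, choose reals $\tau_j>0$ and integers $M_j,L_j$ recursively so that
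\[ \tau_j^p=\theta\,2^{-j}L_{j-1}^{-p},\qquad M_j\ge jM_{j-1}/\tau_j,\qquad L_j=4^{4M_j+4}. \]
The sequences $(M_j)$ and $(L_j)$ are increasing, and
\begin{equation}\label{eqTau}
\sum_j\tau_j^p\le\theta\le1,\qquad L_J^p\sum_{j>J}\tau_j^p\le1\quad\text{for every }J.
\end{equation}

Let $F_j$ be the function given by Lemma~\ref{leF} for $M=M_j$, and put $\Omega(y)=(F_j(y))_j\in\RR^\NN$. Then
\begin{equation}\label{eqOmega}
\|\Omega(y+z)-\Omega(y)-\Omega(z)\|_\infty\le\|y\|_1+\|z\|_1.
\end{equation}
As in \cite{KP}, we form the twisted sum
\[ Z_0=\{(w,y)\in\RR^\NN\times c_{00}:w-\Omega(y)\in\ell_\infty\},\qquad q(w,y)=\kappa\|w-\Omega(y)\|_\infty+\|y\|_1. \]
By \eqref{eqOmega}, $Z_0$ is a vector space and $q$ is a quasi-norm with constant $1+\kappa=2^{1/p-1}$. Let $\|\cdot\|$ be the $p$-norm given by Theorem~\ref{thAR}, and let $Z$ be the completion of $Z_0$.

Let $Z_1$ be the linear span of the vectors $(\Omega(e_i),e_i)$. Then $Z_0=Z_1+(\ell_\infty\times\{0\})$. Fix a sequence $(\zeta_j)$ in the unit ball of $Z_1$, each of whose tails is dense in that ball. Define
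\[ T:\ell_\infty\to Z,\qquad Tw=\sum_jw(j)\tau_j\zeta_j. \]
By \eqref{eqTau}, $T$ is compact and $\|Tw\|^p\le\theta\|w\|_\infty^p\le\frac12\|(w,0)\|^p$. So $w\mapsto(w,0)-Tw$ is an isomorphism of $\ell_\infty$ onto a closed subspace $Y$ of $Z$. We put
\[ G_p=Z/Y, \]
with the quotient $p$-norm and the quotient map $\pi$. For $y\in c_{00}$ and $w\in\ell_\infty$ write
\[ a_j=\pi(\zeta_j),\qquad\psi(y)=\pi(\Omega(y),y),\qquad\iota(w)=\pi(w,0)=\sum_jw(j)\tau_ja_j. \]
Let $D$ be the image under $\iota$ of the closed unit ball of $\ell_\infty$. It is a compact, convex, symmetric subset of the unit ball of $G_p$. The map $\psi$ is homogeneous, and
\begin{equation}\label{eqPsi}
\|\psi(y)\|\le\|y\|_1,\qquad\psi(y)+\psi(z)-\psi(y+z)\in(\|y\|_1+\|z\|_1)D.
\end{equation}
In what follows, $\dist$ refers to the metric $\|g-h\|^p$.

\begin{lemma}\label{leG}
\begin{enumerate}
\item The set $\pi[Z_1]$ is dense in $G_p$. In particular, $G_p$ is separable.
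\item $G_p$ is infinite-dimensional.
\item If $(y_n)$, $(y_n')$ are $\ell_1$-bounded sequences in $c_{00}$ and $(y_n-y_n')$ is totally bounded in $\ell_1$, then $(\psi(y_n)-\psi(y_n'))$ is totally bounded in $G_p$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The set $\pi[Z_0]=\pi[Z_1]+\iota[\ell_\infty]$ is dense, and $\iota[\ell_\infty]$ lies in the closure of $\pi[Z_1]$.

(2) The map $(w,y)\mapsto y$ extends to a bounded operator $Q:Z\to\ell_1$. It is compact on $Y$, because $Q((w,0)-Tw)=-QTw$. If $Y$ had finite codimension, $Q$ would be compact. But $Q$ sends the bounded sequence $(\Omega(e_i),e_i)$ to the sequence $(e_i)$.

(3) Let $S\subseteq c_{00}$ be a finite $\epsilon$-net for $(y_n-y_n')$, where $\epsilon<1$. By \eqref{eqPsi}, each $\psi(y_n)-\psi(y_n')$ is at distance at most $\epsilon^p$ from the compact set $\psi[S]+cD$, for a constant $c$.
\end{proof}

The next lemma shows that signed sums from a wide set approximate vectors of every type, at every prescribed scale.

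\begin{lemma}\label{leWide}
Let $A\subseteq G_p$ be wide, let $\eta,\epsilon>0$, and let $t,m\in\NN$. There are $y\in c_{00}$ of type $t$ with $\min\supp y>m$, and $h\in\Sigma(A)$, such that
\[ \dist(h-\eta\psi(y),\eta D)<\epsilon. \]
\end{lemma}

\begin{proof}
Call a block sequence $(y_n)$ an \emph{$A$-sequence of size $\delta$} if $\|y_n\|_1=\delta$ for all $n$, and there are pairwise disjoint finite sets $B_n\subseteq A$ and elements $h_n\in\Sigma(B_n)$ such that $(h_n-\psi(y_n))$ is totally bounded.

\emph{Step 1. There are $A$-sequences of arbitrarily small positive size.} Given $\gamma>0$, take a uniformly separated sequence $(h_n)$ in $A$ with $\|h_n\|<\gamma$. Lifting $h_n$ to $Z$ and approximating by elements of $Z_0$, we find $y_n'\in c_{00}$ and $w_n\in\ell_\infty$ with
\[ \|y_n'\|_1\le C\gamma,\qquad\|w_n\|_\infty\le C\gamma/\kappa,\qquad h_n-\psi(y_n')-\iota(w_n)\to0. \]
So $(h_n-\psi(y_n'))$ is totally bounded. Passing to a subsequence, assume that $y_n'$ converges coordinatewise to some $y\in\ell_1$, and that $\|y_n'-y\|_1\to\delta\le2C\gamma$. If $\delta=0$, then $(h_n)$ is totally bounded by Lemma~\ref{leG}(3), which is false. Hence $\delta>0$. After passing to a further subsequence, a gliding hump argument gives a block sequence $(y_n)$ with $\|y_n\|_1=\delta$ and $\|y_n'-y-y_n\|_1\to0$. By Lemma~\ref{leG}(3), it is an $A$-sequence.

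\emph{Step 2. Let $(y_n)$ be an $A$-sequence with witnesses $h_n$, let $N$ be even, and let $\gamma>0$. There is an infinite $I\subseteq\NN$ such that, for all $n_1<\dots<n_N$ in $I$, the balanced sums
\[ y=\sum_{i\le N/2}y_{n_i}-\sum_{i>N/2}y_{n_i},\qquad h=\sum_{i\le N/2}h_{n_i}-\sum_{i>N/2}h_{n_i} \]
satisfy $\dist(h-\psi(y),\|y\|_1D)<\gamma$.}

For $s\subseteq\NN$ of size $N/2$, put $y_s=\sum_{n\in s}y_n$ and $d_s=\sum_{n\in s}h_n-\psi(y_s)$. By \eqref{eqPsi}, the $d_s$ form a totally bounded set. Ramsey's theorem gives an infinite $I$ such that $\{d_s:s\subseteq I\}$ has diameter less than $\gamma$. If $s,s'$ are the two halves of $\{n_1,\dots,n_N\}$, then
\[ h-\psi(y)=d_s-d_{s'}+\big(\psi(y_s)-\psi(y_{s'})-\psi(y_s-y_{s'})\big). \]
The last term is in $\|y\|_1D$, as required.

\emph{Step 3. For every $\beta>0$ there is an $A$-sequence $(z_r)$ of size $\beta$ with $|z_r|/\beta\in P_r$ for all $r$.} We construct $z_r$ and its witness $g_r$ recursively. At stage $r$, take an $A$-sequence $(y_n)$ of size $\delta\le\min\{\beta/r^2,1/(2r)\}$. Let $N$ be the least even integer with $N\delta\ge\beta$. Then $N\ge r^2$ and $N\delta\le\beta+1/r$. Dropping finitely many terms, assume that the $y_n$ come after $z_{r-1}$, and that the sets $B_n$ avoid the finitely many elements of $A$ used so far.

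Apply Step 2 with $\gamma=1/r$, and then apply Lemma~\ref{leAv} to $(|y_n|/\delta)_{n\in I}$. This gives balanced sums $y,h$ with
\[ |y|/(N\delta)\in P_r,\qquad\dist(h-\psi(y),N\delta D)<1/r. \]
Put $z_r=\beta y/(N\delta)$ and $g_r=h$. By homogeneity, $\|\psi(y)-\psi(z_r)\|\le1/r$. So $\dist(g_r-\psi(z_r),(\beta+1)D)\to0$, and $(z_r)$ is an $A$-sequence.

To finish, take $(z_r)$ as in Step 3 for $\beta=\eta/N_t$, and drop the terms whose supports meet $\{1,\dots,m\}$. Apply Step 2 with $N=N_t$ and $\gamma=\epsilon$. Since the sets $P_r$ decrease, Lemma~\ref{leType}(1) applies to the subsequence $(|z_r|/\beta)_{r\in I}$. It gives a balanced sum of the form $\eta y$ with $y$ of type $t$. The corresponding $h$ is as required.
\end{proof}

\begin{theorem}\label{thMain}
For every $0<p<1$, the space $G_p$ is a separable infinite-dimensional $p$-Banach space in which $\Sigma(A)$ is dense for every wide set $A$.
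\end{theorem}

\begin{proof}
Let $A$ be wide. We show that for all $R>0$ and $J\in\NN$,
\begin{equation}\label{eqGoal}
\dist(Ra_J,\Sigma(A))\le5(16R/J)^p.
\end{equation}
Every element of $\pi[Z_1]$ is, for some $R$, the limit of a subsequence of $(Ra_J)_J$. So, by Lemma~\ref{leG}, this will prove the theorem.

Put $L=L_J$ and
\[ \mu=\frac{8R}{\tau_JM_J},\qquad\eta=\frac\mu L,\qquad\epsilon=\frac{\mu^p}L. \]
Note that $M_{J-1}\mu\le8R/J$. Enumerate the pairs $(t,m)$ and apply Lemma~\ref{leWide} to each in turn, every time removing from $A$ the finitely many elements already used. The resulting vectors, together with their negatives, form a rich set.

By Lemma~\ref{leF}(3), we get $y_1\prec\dots\prec y_L$ with $\|y_i\|_1=1$, and signed sums $h_1,\dots,h_L$ over pairwise disjoint subsets of $A$, such that
\[ \dist(h_i-\eta\psi(y_i),\eta D)<\epsilon,\qquad F_J\Big(\sum_iy_i\Big)-\sum_iF_J(y_i)\ge M_JL/8. \]
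For $l\le L$ put
\[ s_l=y_1+\dots+y_l,\qquad c_l=\eta\Big(\Omega(s_l)-\sum_{i\le l}\Omega(y_i)\Big). \]
Then $c_1=0$, and $\|c_{l+1}-c_l\|_\infty\le\mu$ by \eqref{eqOmega}. In particular, $\|c_l\|_\infty\le L\mu$. For $j<J$, Lemma~\ref{leF}(1) gives $|c_l(j)|\le2M_{J-1}\mu$. Finally, $c_L(J)\ge M_J\mu/8=R/\tau_J$. Hence we can fix $l$ with $|c_l(J)-R/\tau_J|\le\mu$. By \eqref{eqTau},
\[ \|\iota(c_l)-Ra_J\|^p\le(2M_{J-1}\mu)^p\sum_{j\le J}\tau_j^p+(L\mu)^p\sum_{j>J}\tau_j^p\le(2M_{J-1}\mu)^p+\mu^p. \]

Let $h=h_1+\dots+h_l\in\Sigma(A)$. We have $\eta\sum_{i\le l}\psi(y_i)=\eta\psi(s_l)-\iota(c_l)$. So $h+\iota(c_l)$ is within distance $L\epsilon=\mu^p$ of the set $\eta\psi(s_l)+\mu D$. As $\|\eta\psi(s_l)\|\le\mu$, this gives $\|h+\iota(c_l)\|^p\le3\mu^p$. Altogether,
\[ \|h+Ra_J\|^p\le5(2M_{J-1}\mu)^p\le5(16R/J)^p. \]
Since $-h\in\Sigma(A)$, this proves \eqref{eqGoal}.
\end{proof}

\begin{corollary}\label{coAtomic}
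Every proper closed subgroup of $G_p$ is locally compact, and every proper closed linear subspace of $G_p$ is finite-dimensional.
\end{corollary}

\begin{proof}
A closed subgroup $H$ that is not locally compact is wide, so $H=\Sigma(H)$ is dense. A locally compact Hausdorff topological vector space is finite-dimensional.
\end{proof}

\section{Applications}

We first give a sufficient condition for essential countability. It is in the spirit of Hjorth's work on stormy actions \cite{Hj}. We do not assume that the orbit equivalence relation is Borel.

\begin{lemma}\label{leOpen}
Let an abelian Polish group $G$ act continuously on a Polish space $X$. Suppose that for every $x\in X$ there is $r>0$ such that
\begin{equation}\label{eqOpen}
g_n\in B(r)\text{ for all }n\ \text{ and }\ g_nx\to x\quad\Longrightarrow\quad\dist(g_n,G_x)\to0.
\end{equation}
Then the action is essentially countable.
\end{lemma}

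\begin{proof}
Fix a countable basis of $X$. For an open set $U$ and $r,\epsilon>0$, the condition
\[ U\cap B(r)x\subseteq\overline{B(\epsilon)x} \]
is Borel in $x$, since it can be tested on a countable dense subset of $G$. Let $X_r$ be the set of those $x$ such that, for every rational $\epsilon>0$, this condition holds for some basic $U\ni x$. The set $X_r$ is Borel. If \eqref{eqOpen} holds for $x$ and $r$, then $x\in X_r$. So the sets $X_r$, with $r$ rational, cover $X$.

Conversely, we claim that if $x\in X_r$, then \eqref{eqOpen} holds with $r/2$ in place of $r$. Let $0<\epsilon<r/2$. Choose a neighborhood basis $U_0\supseteq U_1\supseteq\cdots$ of open sets at $x$ with
\[ U_n\cap B(r)x\subseteq\overline{B(2^{-n-1}\epsilon)x}. \]
Let $k_0\in B(r/2)$ satisfy $k_0x\in U_0$. Given $k_n\in B(r)$ with $k_nx\in U_n$, pick $b_n\in B(2^{-n-1}\epsilon)$ such that $b_nx$ lies in the neighborhood $k_nU_{n+1}$ of $k_nx$. Put $k_{n+1}=b_n-k_n$. Then $k_{n+1}x\in U_{n+1}$ and $d(k_{n+1},0)<d(k_0,0)+\epsilon<r$, so the construction continues. The sequence $(-1)^nk_n$ converges to some $k$ with $d(k,k_0)\le\epsilon$. As $k_{2n}x\to x$, we have $k\in G_x$. Thus $\dist(k_0,G_x)\le\epsilon$, which proves the claim.

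Enumerate the pairs $(r,U)$ with $r>0$ rational and $U$ basic. Assign to $x$ the first pair such that $x\in X_r\cap U$ and $U\cap B(r)x\subseteq\overline{B(r/4)x}$. Put
\[ W(x)=U\cap B(r/4)x,\qquad\varphi(x)=\overline{W(x)}\in\mathcal F(X). \]
The map $\varphi$ is Borel. Since $U$ is open, $U\cap B(r)x\subseteq\varphi(x)$.

Suppose that $x$ and $y$ are assigned the same pair $(r,U)$, and that $y\in B(r/2)x$. Then $W(y)\subseteq U\cap B(r)x\subseteq\varphi(x)$. By symmetry, $\varphi(x)=\varphi(y)$. Since $G$ is separable, it follows that $\varphi$ takes countably many values on each orbit.

Next, the map $g\mapsto gx$ from the open set $O=\{g\in B(r/4):gx\in U\}$ onto $W(x)$ is open. Indeed, suppose that $g_n,g\in O$ and $g_nx\to gx$. Then $g_n-g\in B(r/2)$ and $(g_n-g)x\to x$. By the claim, there are $k_n\in G_x$ with $g_n-k_n\to g$, and $(g_n-k_n)x=g_nx$. This proves openness. Hence $W(x)$ is Polish, so it is a dense $G_\delta$ subset of $\varphi(x)$. If $\varphi(x)=\varphi(y)$, then $W(x)$ and $W(y)$ must meet, so $x$ and $y$ lie in the same orbit.

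Finally, for every $x$, some value of $g\mapsto\varphi(gx)$ is taken on a nonmeager set. So $x$ and $y$ lie in the same orbit if and only if $\{(g,g'):\varphi(gx)=\varphi(g'y)\}$ is nonmeager in $G^2$. The orbit equivalence relation is therefore Borel, and Lemma~\ref{leKe} applies.
\end{proof}

The action built in the next proof, by translations of sequences of closed sets, is of the kind used by Solecki in \cite{So}.

\begin{theorem}\label{thChar}
For an abelian Polish group $G$, the following are equivalent.
\begin{enumerate}
\item Some Borel action of $G$ on a standard Borel space is not essentially countable.
\item There are a closed subgroup $H\le G$ and a countable wide set $A\subseteq G/H$ with $\Sigma_\infty(A)=\{0\}$.
\end{enumerate}
\end{theorem}

\begin{proof}
(1)$\Rightarrow$(2). We may assume that the action is continuous. By Lemma~\ref{leOpen}, there is a point $x$ for which \eqref{eqOpen} fails for every $r$. Put $H=G_x$. The group $G/H$ acts freely and continuously on the orbit of $x$, taken with its relative topology.

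For every $k$ there is a sequence $(g_{k,n})_n$ in the ball $B(1/k)$ of $G/H$ that stays away from $0$ and satisfies $g_{k,n}x\to x$. It has no convergent subsequence, since the limit would fix $x$. So it takes infinitely many values, and no infinite set of its values is totally bounded.

Let $U_1\supseteq U_2\supseteq\cdots$ be a basis of open neighborhoods of $x$ in the orbit. Let $(k_j)$ list each natural number infinitely often. Choose distinct elements $h_j\in\{g_{k_j,n}:n\in\NN\}$ recursively so that
\[ \Big(\sum_{j\in s}h_j\Big)x\in U_{\min s}\quad\text{for every nonempty finite }s\subseteq\NN. \]
This is possible because, at step $j$, we only need $h_jx$ to lie in a certain neighborhood of $x$. The set $A=\{h_j:j\in\NN\}$ is wide.

Let $a\in G/H$ be nonzero. As $ax\ne x$, there are $n$ and a neighborhood $V$ of $a$ with $VU_n\cap U_n=\emptyset$. Every element of $\Sigma(\{h_j:j\ge n\})$ has the form $b-b'$ with $bx,b'x\in U_n$. It moves $b'x$ to $bx$, so it is not in $V$. Thus $a\notin\Sigma_\infty(A)$.

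(2)$\Rightarrow$(1). An action of $G/H$ is also an action of $G$, so assume that $H=\{0\}$. Enumerate $A=\{h_j:j\in\NN\}$ without repetitions. For $\alpha,\beta\in2^\NN$, write $\alpha E_0\beta$ if they differ in finitely many places, and in that case put $c(\alpha,\beta)=\sum_j(\alpha(j)-\beta(j))h_j$. Let $G$ act by translation on $X=\mathcal F(G)^{2^{<\NN}}$. Define $x_\alpha\in X$ by
\[ x_\alpha(s)=\overline{\{c(\alpha,\beta):\beta E_0\alpha,\ \beta\text{ extends }s\}}. \]
The map $\alpha\mapsto x_\alpha$ is Borel, and $x_{\alpha'}=c(\alpha',\alpha)x_\alpha$ whenever $\alpha'E_0\alpha$. Moreover,
\[ 0\in x_\alpha(\alpha{\upharpoonright}n)\subseteq\overline{\Sigma(\{h_j:j>n\})}\quad\text{for all }n. \]
So the stabilizer of $x_\alpha$ is contained in $\Sigma_\infty(A)$, and is trivial.

Suppose that $\xi$ is a Borel reduction of the orbit equivalence relation on $X$ to a relation with countable classes. For every $\alpha$, the Borel map $g\mapsto\xi(gx_\alpha)$ has countable range. So it is constant on a comeager subset of some nonempty basic open set. Fix a basic open $O\subseteq G$ that works for a nonmeager set $S$ of $\alpha$'s, where $S$ is the set of all $\alpha$ for which $O$ works. For $\alpha\in S$, let $\xi'(\alpha)$ be the constant value. Both $S$ and $\xi'$ are Borel, and $S$ is comeager in the cylinder determined by some string of length $n$. Put
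\[ J=\{j>n:h_j\in O-O\}. \]
Since $A$ is wide, the set $\{h_j:j\in J\}$ is not totally bounded. If $\alpha,\alpha'\in S$ differ only at some $j\in J$, then $x_{\alpha'}=(\pm h_j)x_\alpha$. As $O$ meets $O\pm h_j$, we get $\xi'(\alpha)=\xi'(\alpha')$.

By the Kuratowski--Ulam theorem, we can fix the coordinates outside $J$ so that $S$ is comeager in the resulting copy of $2^J$. By the topological zero-one law, $\xi'$ is constant on a comeager subset of this copy. The corresponding points $x_\alpha$ lie in the orbit of a single point $x_*$. Thus $x_\alpha=g_\alpha x_*$ for a unique $g_\alpha\in G$, which depends on $\alpha$ in a Borel way.

Choose a comeager subset of $2^J$, invariant under finite changes, on which $\alpha\mapsto g_\alpha$ is defined and continuous. Take $\alpha$ in this set, and let $\alpha^j$ be $\alpha$ with the $j$th coordinate changed. Then
\[ \pm h_j=g_{\alpha^j}-g_\alpha\to0\quad\text{as }j\to\infty\text{ in }J. \]
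So $\{h_j:j\in J\}$ is totally bounded, a contradiction.
\end{proof}

Let us see how Theorem~\ref{thChar} recovers the known results for abelian pro-countable groups \cite{Ma} and Banach spaces \cite{So}. In both cases a sequence of continuous characters $\chi_i$ separates points. Suppose that the group is not locally compact, and fix an infinite $\delta_k$-separated set $A_k\subseteq B(1/k)$ for each $k$. Let $(k_j)$ list each natural number infinitely often. By compactness of the circle, we can choose $h_j\in A_{k_j}-A_{k_j}$, at distance at least $\delta_{k_j}/2$ from the earlier terms, with $|\chi_i(h_j)-1|<2^{-j}$ for $i\le j$. The set $A=\{h_j:j\in\NN\}$ is wide. Every $\chi_i$ equals $1$ on $\Sigma_\infty(A)$, so $\Sigma_\infty(A)=\{0\}$.

For the groups $G_p$, on the other hand, condition (2) fails.

\begin{theorem}\label{thKechris}
For every $0<p<1$, the abelian Polish group $G_p$ is not locally compact, and every Borel action of $G_p$ on a standard Borel space is essentially countable.
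\end{theorem}

\begin{proof}
The group is not locally compact because it is an infinite-dimensional vector space. Let $H\le G_p$ be closed, and let $A\subseteq G_p/H$ be wide. In particular, $G_p/H\ne\{0\}$. Let $B\subseteq A$ be finite. For each $a\in A\setminus B$ choose a preimage $\tilde a\in G_p$ with $d(\tilde a,0)\le2d(a,0)$. The quotient map sends totally bounded sets to totally bounded sets, so these preimages form a wide set. By Theorem~\ref{thMain}, their signed sums are dense in $G_p$. Hence $\Sigma(A\setminus B)$ is dense in $G_p/H$.

As $B$ was arbitrary, $\Sigma_\infty(A)=G_p/H\ne\{0\}$. So condition (2) of Theorem~\ref{thChar} fails, and therefore so does condition (1).
\end{proof}

\end{document}
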